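\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\on}{\operatorname}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\Sq}{\on{Sq}}
\newcommand{\Tor}{\on{Tor}}
\renewcommand{\d}{{\on{d}}}

\begin{document}

\title[Integral cohomology of homogeneous spaces]{Clifford algebras and the integral\\ cohomology of homogeneous spaces}
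\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The models of Cartan and Chevalley-Koszul compute the real cohomology rings
of homogeneous spaces and principal bundles. We prove an integral version,
including the cup product. The exterior algebra is replaced by a Clifford
algebra, whose quadratic form is given by a closed formula involving a
Steenrod square. The result determines the ring $H^*(G/K;\Z)$ for every compact
connected Lie group $G$, with or without torsion, and every closed connected
subgroup $K$ without torsion. It also applies to biquotients, and to principal
bundles over spaces whose cohomology is an evenly graded complete
intersection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Consider a compact connected Lie group $G$ and a closed connected subgroup
$K$. Write $H^*(BG;\R)=\R[x_1,\ldots,x_l]$, and let $f_j$ be the restriction
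of $x_j$ to $BK$. Cartan \cite{cartan} identified the real cohomology ring of
$G/K$ with the cohomology of the differential algebra
\begin{equation}\label{eq:cartan}
H^*(BK)\otimes\wedge(y_1,\ldots,y_l),\qquad \d y_j=f_j .
\end{equation}
This is an instance of the Chevalley-Koszul model of a principal bundle.
Alekseev-Meinrenken \cite{am} determined how that model, and the small Cartan
model dual to it, interact with module structures, homomorphisms and
products. Their methods require a field of characteristic zero.

Over the integers there are two difficulties. First, $H^*(BG;\Z)$ is not a
polynomial algebra if the homology of $G$ has torsion, as it does for all
exceptional groups. Second, even when \eqref{eq:cartan} is defined it may give
the wrong product. The quotient of $U(2)$ by its center is $\RP^3$, whose
mod $2$ class of degree one has a nonzero square \cite{baum}.

In this paper we overcome both difficulties. Suppose that $K$ has no torsion, so
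that $H^*(BK;\Z)=\Z[z_1,\ldots,z_n]$, and assume for the moment that $G$ has no
torsion either. Choose integral classes
\[ \theta_\nu\equiv \Sq^{|z_\nu|-2}z_\nu,\qquad
\tau_j\equiv\Sq^{|x_j|-2}x_j \pmod 2 \]
on $BK$ and $BG$, respectively. We show that \eqref{eq:cartan} computes the
cohomology \emph{ring} of $G/K$, with coefficients in any commutative ring,
once the exterior relations are replaced by the Clifford relations
\begin{equation}\label{eq:intro}
\begin{split}
y_iy_j+y_jy_i&=\sum_\nu\theta_\nu\,\frac{\partial f_i}{\partial z_\nu}\,
\frac{\partial f_j}{\partial z_\nu}\qquad(i\ne j),\\
y_j^2&=\frac12\Big(\sum_\nu\theta_\nu\Big(\frac{\partial f_j}{\partial z_\nu}\Big)^2
-\tau_j|_{BK}\Big).
\end{split}
\end{equation}
The expression in parentheses is always divisible by $2$. For $\RP^3$ one
has $f_1=2z$, and the formula reads $y_1^2=z$.

Our main result, Theorem \ref{th:main}, is more general. It allows us to replace
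$BK$ by any space $B$ whose cohomology is a torsion free, evenly graded complete
intersection. Each relation in $H^*(B)$ then contributes one more Clifford
generator. This is what removes the hypothesis on $G$. Indeed, if $T\subset G$
is a maximal torus, then $G/K$ is homotopy equivalent to a principal $T$-bundle
over the Borel construction $EK\times_K(G/T)$, and the cohomology of the latter
is a complete intersection for every $G$. We obtain a Clifford model for the
ring $H^*(G/K;\Z)$, and in particular an additive isomorphism
\begin{equation}\label{eq:introtor}
H^*(G/K;\Z)\cong\Tor_{H^*(BT;\Z)}\big(H^*_K(G/T;\Z),\Z\big).
\end{equation}
After inverting $2$, the two sides are isomorphic as rings.

These questions have a long history. When $BG$ and $BK$ both have evenly graded
polynomial cohomology, the additive form of Cartan's theorem was established,
in varying generality, by Borel \cite{borel}, Baum \cite{baum}, Gugenheim-May
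\cite{gm}, Husemoller-Moore-Stasheff \cite{hms}, Munkholm \cite{munk} and Wolf
\cite{wolf}. The closest predecessor of our result is the theorem of Franz
\cite{franz}, who proved under the same hypothesis that \eqref{eq:cartan}
gives the correct product \emph{provided that $2$ is invertible}. Carlson
\cite{carlson} extended this to biquotients. A quadratic correction to the
product on a Koszul complex was found by Franz \cite{franztoric} in the setting
of smooth toric varieties. For groups with torsion, Kac \cite{kac} studied the
Leray-Serre spectral sequence of $G\to G/T$ over a field. Its degeneration over
$\Z$ was obtained for simply connected groups by Duan-Zhao \cite{dz}, using
Schubert calculus and the classification. The case $K=\{1\}$ of
\eqref{eq:introtor} gives a proof for all $G$ at once.

The proof borrows two ideas from stable homotopy theory. One is that a
polynomial algebra, viewed as an $\EE_2$-algebra, has only even cells (Lurie
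\cite{rot}, Hahn-Wilson \cite{hw}; see \cite{bg,horel} for related formality
results for $BG$). It lets us turn the cochains on $B$ into an
algebra over a polynomial ring. The other is that products on a regular
quotient are governed by a quadratic form (Strickland \cite{strick},
Jeanneret-W\"uthrich \cite{jw}). The main new step is the computation of this
form. We do this by doubling the variables, which avoids all explicit cochain
operations.

We do not treat isotropy groups $K$ at their torsion primes; doing so would
include the computation of $H^*(BK;\Z)$ for all $K$. Our isomorphisms depend
on choices, and we make no claim of naturality. They are isomorphisms of
cohomology rings, and are not claimed to preserve Massey products.

Section \ref{sec:prel} contains the background on Clifford algebras and
$\EE_2$-algebras. The quadratic form is defined and computed in Section
\ref{sec:form}. In Section \ref{sec:model} we state and prove the main theorem,
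and Section \ref{sec:homog} gives the applications to Lie groups.

\section{Preliminaries}\label{sec:prel}

\subsection{Even spaces}\label{subsec:even}
We fix a subring $k\subset\Q$; the main case is $k=\Z$. The letter $L$ denotes
an arbitrary commutative $k$-algebra, used as a ring of coefficients.
Differentials have degree $+1$, and the Koszul sign rule is in force. A
\emph{polynomial algebra} has finitely many generators, all of positive even
degree, and zero differential. A sequence of homogeneous elements of positive even degree in a
commutative graded ring is called \emph{regular} if its Koszul complex is a
resolution of the quotient ring. A \emph{complete intersection} is a quotient
of a polynomial algebra by a regular sequence.

Spaces are connected CW complexes $X$ such that each $H_i(X;k)$ is finitely
generated over $k$. We write $H^*(X)$ and $C^*(X)$ for cohomology and cochains with
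coefficients in $k$. We call $X$ \emph{even} if $H^*(X)$ is free over $k$ and
vanishes in odd degrees.

Suppose that $X$ is even and $\frac12\notin k$. Then $H^*(X;\F_2)=H^*(X)/2$. For a
homogeneous class $v$ of positive degree put
\[ \Sq_2v=\Sq^{|v|-2}v\in H^{2|v|-2}(X)/2 .\]
Since the odd squares vanish, the Cartan formula gives
$\Sq_2(vw)=v^2\Sq_2w+w^2\Sq_2v$. Hence, for any homogeneous polynomial $p$,
\begin{equation}\label{eq:sq}
\Sq_2\,p(v_1,\ldots,v_n)=\sum_\nu(\partial_\nu p)(v_1,\ldots,v_n)^2\,\Sq_2v_\nu ,
\end{equation}
where $\partial_\nu$ is the partial derivative in the $\nu$th variable. A
\emph{lift} of $\Sq_2v$ is a class in $H^{2|v|-2}(X)$ reducing to it. If
$\frac12\in k$, every class of this degree counts as a lift.

\subsection{Clifford algebras}\label{subsec:cliff}
Let $Q$ be an evenly graded commutative ring, and $V$ a free $Q$-module with basis
$y_1,\ldots,y_m$ of odd degrees. A quadratic form $q$ on $V$ is specified by
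elements $q_j,b_{ij}\in Q$ for $i<j$, which we take to be homogeneous of degrees
$2|y_j|$ and $|y_i|+|y_j|$. Its Clifford algebra $\Cl_Q(q)$ is the graded
$Q$-algebra with relations
\[ y_j^2=q_j,\qquad y_iy_j+y_jy_i=b_{ij}. \]
It is a free $Q$-module on the ordered monomials $y_J=y_{j_1}\cdots y_{j_r}$,
where $J=\{j_1<\cdots<j_r\}$. Every linear form $\lambda\colon V\to Q$ extends
to a $Q$-linear odd derivation $\iota(\lambda)$. These derivations
anticommute and square to zero.

Given $f_j\in Q$ of degree $|y_j|+1$, define a linear form by $f(y_j)=f_j$, and
equip $\Cl_Q(q)$ with the differential $\d=\iota(f)$. In the basis $y_J$, the
underlying complex is the Koszul complex of $f_1,\ldots,f_m$. Only the product
depends on $q$.

\begin{lemma}\label{lem:twist}
Let $\lambda,\mu$ be homogeneous linear forms on $V$ such that $\lambda\mu$ has the same
degree as $q$. Suppose that either
\begin{enumerate}
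\item[(a)] $\lambda$ takes values in the ideal $(f_1,\ldots,f_m)$, or
\item[(b)] $Q=L[z_1,\ldots,z_n]$, and $\lambda(y_j)=\partial_\nu f_j$ for some
$\nu$ and all $j$.
\end{enumerate}
Then $H(\Cl_Q(q),\d)\cong H(\Cl_Q(q+\lambda\mu),\d)$ as graded $Q$-algebras.
\end{lemma}
\begin{proof}
Define a new product on $\Cl_Q(q)$ by precomposing the old one with $1-N$, where
$N=\iota(\lambda)\otimes\iota(\mu)$. That is,
\[ \alpha*\beta=\alpha\beta-(-1)^{|\alpha|}\,\iota(\lambda)\alpha\cdot\iota(\mu)\beta .\]
The two threefold products are obtained from the old one by precomposing with
$(1-N_{13}-N_{23})(1-N_{12})$ and $(1-N_{12}-N_{13})(1-N_{23})$. These operators
agree, because the $N_{ij}$ commute and $N_{13}N_{12}=N_{13}N_{23}=0$. Thus $*$
is associative. Since $N$ commutes with the differential of the tensor product,
$\d$ is a derivation of $*$.

For $y\in V$ we have $y*y=q(y)+\lambda(y)\mu(y)$. This gives a homomorphism of
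differential algebras from $\Cl_Q(q+\lambda\mu)$ to $(\Cl_Q(q),*)$. It is
unitriangular in the bases $y_J$, and so is an isomorphism.

The two products agree in cohomology if $\iota(\lambda)$ takes cocycles to
coboundaries. In case (a), write $\lambda=\sum_jf_j\lambda_j$. For a cocycle
$\alpha$ we have $\iota(\lambda)\alpha=\d\sum_jy_j\,\iota(\lambda_j)\alpha$. In
case (b), let $\partial_\nu$ act on the coefficients with respect to the basis
$y_J$. Then $\iota(\lambda)=\partial_\nu\d-\d\partial_\nu$.
\end{proof}

By repeated use of (a), the cohomology ring depends only on the classes of $q_j$
and $b_{ij}$ modulo $(f_1,\ldots,f_m)$.

\subsection{$\EE_2$-algebras}\label{subsec:e2}
We consider $\EE_n$-algebras in the derived $\infty$-category of $k$, with
\cite{ha} as our reference. The cochains $C^*(X)$ form an $\EE_\infty$-algebra,
functorially in $X$. A polynomial algebra over $k$ is strictly commutative, so it
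is an $\EE_\infty$-algebra too. A homomorphism of graded rings between polynomial
algebras will be called a \emph{strict} map.

The functor sending an $\EE_1$-algebra $A$ to its $k$-linear $\infty$-category
$\D(A)$ of left modules, and a map $\phi$ to extension of scalars $\phi^*$, is
symmetric monoidal \cite[4.8.5.16]{ha}. By Dunn additivity \cite[5.1.2.2]{ha}, it
takes $\EE_2$-algebras to monoidal categories, and $\EE_2$-maps to monoidal
functors. The right adjoint $\phi_*$, restriction of scalars, is then lax
monoidal \cite[7.3.2.7]{ha}.

For a polynomial algebra $R$, the monoidal structure on $\D(R)$ is the usual
derived tensor product. Associative algebras in $\D(R)$, and maps between them,
are represented by differential graded (dg) $R$-algebras and zigzags of
homomorphisms \cite[4.1.8.4]{ha}. Hence an $\EE_2$-map $\phi\colon R\to C$
determines, up to quasi-isomorphism, a dg $R$-algebra
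\[ F_\phi=\phi_*C,\qquad H(F_\phi)=H(C). \]
Note that $R$ is strictly central in $F_\phi$. We take $F_\phi$ to be cofibrant as a
dg $R$-module. The construction has the following properties.
\begin{enumerate}
\item[(F1)] An $\EE_2$-map $g\colon C\to C'$ gives a map of $R$-algebras
$F_\phi\to F_{g\phi}$, inducing $g$ in cohomology.
\item[(F2)] If $j\colon R'\to R$ is strict, then $F_{\phi j}$ is $F_\phi$ with
scalars restricted to $R'$.
\item[(F3)] For two maps $\phi_i\colon R_i\to C_i$, one has
$F_{\phi_1\otimes\phi_2}\simeq F_{\phi_1}\otimes_kF_{\phi_2}$ as algebras over
$R_1\otimes_kR_2$.
\item[(F4)] If $g\phi$ is homotopic to the \emph{trivial} map $R\to k\to C'$,
given by augmentation and unit, then the resulting map
$k\otimes_RF_\phi\to C'$ is a map of algebras.
\end{enumerate}
Here (F1) is $\phi_*$ applied to the unit $C\to g_*C'$, and (F2) is the identity
$(\phi j)_*=j_*\phi_*$. Property (F3) holds since $A\mapsto\D(A)$ is symmetric
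monoidal. The map in (F4) is adjoint to the one in (F1), by (F2) applied to the
augmentation.

Finally, if $C$ is an $\EE_\infty$-algebra, its multiplication
$C\otimes C\to C$ is an $\EE_\infty$-map. We may therefore define the
\emph{product} of two $\EE_2$-maps $\phi_i\colon R_i\to C$ as
\[ \phi_1\cdot\phi_2\colon\ R_1\otimes_kR_2
\xrightarrow{\ \phi_1\otimes\phi_2\ }C\otimes C\longrightarrow C. \]
Up to homotopy, this operation is associative and commutative, is preserved by
$\EE_\infty$-maps $C\to C'$, and restricts to $\phi_i$ on $R_i$.

\section{A canonical quadratic form}\label{sec:form}

\subsection{Maps out of polynomial algebras}
For an $\EE_2$-map $\phi\colon R\to C$ and $a\in R$, we write $\phi(a)\in H(C)$
for the image of $a$ in cohomology. The following lemma is a version of the even
cell arguments in \cite{rot,hw}.

\begin{lemma}\label{lem:cells}
Let $g\colon C\to C'$ be a map of $\EE_2$-algebras without odd cohomology, which
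is surjective in cohomology. Let $|z|=2n>0$, let $\phi'\colon k[z]\to C'$ be an
$\EE_2$-map, and let $v\in H^{2n}(C)$ satisfy $g(v)=\phi'(z)$. Then there is an
$\EE_2$-map $\phi\colon k[z]\to C$ with $\phi(z)=v$ and $g\phi\simeq\phi'$.
\end{lemma}
Taking $C'=0$, we see that every class in $H^{2n}(C)$ is of the form $\phi(z)$.
\begin{proof}
Give $z$ the weight $1$, and work with augmented $\EE_2$-algebras graded by
weight. We construct a sequence $k=A_0\to A_1\to\cdots$ over $k[z]$, such that
$A_j\to k[z]$ is an equivalence in weights $\le j$. Let $M_j$ be the fiber of
$A_{j-1}\to k[z]$ in weight $j$, and let $A_j$ be the pushout of $\EE_2$-algebras
\[ k\longleftarrow\on{Free}_{\EE_2}(M_j)\longrightarrow A_{j-1}. \]
This leaves the weights $<j$ unchanged, and cones off $M_j$ in weight $j$. Hence
$A_j$ has the required property, and the colimit is $k[z]$.

The functor $\on{Ind}$ of derived $\EE_2$-indecomposables preserves colimits and
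takes $\on{Free}_{\EE_2}(M)$ to $M$. The weight $j$ part of $\on{Ind}(k[z])$ is
therefore $M_j[1]$. On the other hand, $k\oplus\on{Ind}(A)[2]$ is the twofold bar
construction of $A$, see \cite{bm} or \cite[Section 13]{gkrw}. The bar
construction of $k[z]$ is an exterior algebra on one generator of weight $1$ and
degree $2n-1$. Its bar construction, in turn, consists of one copy of $k$ in each
weight $j$, in degree $j(2n-2)$. We conclude that $M_j$ is a copy of $k$ in the
odd degree $j(2n-2)+3$.

Now forget the weights. The algebra $A_1$ is free on $z$, so $\phi'|_{A_1}$ has a
lift to $C$ taking $z$ to $v$. The obstruction to extending a lift from
$A_{j-1}$ to $A_j$ is a homotopy class of maps from $M_j$ to the fiber of $g$.
The cohomology of this fiber is the kernel of $H(C)\to H(C')$, which vanishes in
odd degrees. So all obstructions are zero.
\end{proof}

\subsection{The form $q_\phi$}\label{subsec:q}
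Let $R$ be a polynomial algebra, $F$ a dg $R$-algebra without odd cohomology, and
$I$ the kernel of $R\to H(F)$. For homogeneous $a\in I$ choose $u_a\in F$ with
$\d u_a=a$. Since $R$ is central, $u_a^2$ and $u_au_c+u_cu_a$ are cocycles. Put
\[ q(a)=[u_a^2],\qquad b(a,c)=[u_au_c+u_cu_a]\qquad\text{in }H(F). \]
These classes do not depend on the choices. Indeed, $u_a$ can only be changed by
a coboundary $\d s$, and
\[ \d s\,u_c+u_c\,\d s=\d(su_c-u_cs),\qquad(\d s)^2=\d(s\,\d s). \]
It follows that $b$ is symmetric and $R$-bilinear, and that
\[ q(ra)=r^2q(a),\qquad q(a+c)=q(a)+q(c)+b(a,c),\qquad b(a,a)=2q(a). \]
For $F=F_\phi$ we write $I_\phi,q_\phi,b_\phi$. By (F1) and (F2), the forms are
compatible with composition by $\EE_2$-maps on the left and by strict maps on the
right.

Call an $\EE_\infty$-algebra \emph{even} if its cohomology is free over $k$ and
vanishes in odd degrees.

\begin{lemma}\label{lem:orth}
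Let $C$ be an even $\EE_\infty$-algebra, and $\phi=\phi_1\cdot\phi_2$ a product of
$\EE_2$-maps $\phi_i\colon R_i\to C$. Then $q_\phi,b_\phi$ restrict to
$q_{\phi_i},b_{\phi_i}$ on $I_{\phi_i}$, and $b_\phi(I_{\phi_1},I_{\phi_2})=0$.
\end{lemma}
\begin{proof}
The first claim follows from (F2). For the second, note that $C\otimes C$ is even.
By (F1) and (F3) we may compute in $F_{\phi_1}\otimes_kF_{\phi_2}$, where
$u_a\otimes1$ and $1\otimes u_c$ anticommute.
\end{proof}

\subsection{Doubling the variables}
The form $q_\phi$ is only defined on elements that vanish in cohomology. We obtain
an invariant of the variable $z$ itself by comparing it with a second copy.

\begin{definition}\label{def:theta}
Let $C$ be an even $\EE_\infty$-algebra and $\phi\colon k[z]\to C$ an
$\EE_2$-map. Form the product $\phi\cdot\phi\colon k[z,z']\to C$, and put
\[ \theta(\phi)=q_{\phi\cdot\phi}(z-z')\in H^{2|z|-2}(C). \]
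\end{definition}
For a map $g$ of even $\EE_\infty$-algebras we have
$\theta(g\phi)=g(\theta(\phi))$. If $\phi$ is trivial, then $\phi\cdot\phi$
factors through the strict map $k[z,z']\to k$, and hence $\theta(\phi)=0$.

\begin{theorem}\label{th:chain}
Let $C$ be an even $\EE_\infty$-algebra, and let
$\phi\colon k[z_1,\ldots,z_n]\to C$ be the product of $\EE_2$-maps
$\phi_\nu\colon k[z_\nu]\to C$. Then, for homogeneous $a,c\in I_\phi$,
\begin{equation}\label{eq:chain}
2q_\phi(a)=\sum_\nu\theta(\phi_\nu)\,\phi(\partial_\nu a)^2,\qquad
b_\phi(a,c)=\sum_\nu\theta(\phi_\nu)\,\phi(\partial_\nu a)\,\phi(\partial_\nu c).
\end{equation}
\end{theorem}
\begin{proof}
Let $\Psi=\phi\cdot\phi\colon k[z_1,\ldots,z_n,z_1',\ldots,z_n']\to C$, and put
$\Delta a=a(z)-a(z')$. We evaluate $q_\Psi(\Delta a)$ in two ways. First, by Lemma
\ref{lem:orth} the elements $a(z)$ and $a(z')$ are orthogonal, and
\[ q_\Psi(\Delta a)=2q_\phi(a). \]
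Second, $\Psi$ is homotopic to the product of the $n$ maps
$\phi_\nu\cdot\phi_\nu$. By the same lemma, the elements
$\zeta_\nu=z_\nu-z_\nu'$ are pairwise orthogonal, and
$q_\Psi(\zeta_\nu)=\theta(\phi_\nu)$. Write $\Delta a=\sum_\nu g_\nu\zeta_\nu$
with $g_\nu$ homogeneous. Then $g_\nu$ becomes $\partial_\nu a$ on setting $z'=z$,
so that $\Psi(g_\nu)=\phi(\partial_\nu a)$. Therefore
\[ q_\Psi(\Delta a)=\sum_\nu\theta(\phi_\nu)\,\phi(\partial_\nu a)^2. \]
This proves the first formula. The same two evaluations of
$b_\Psi(\Delta a,\Delta c)$ give twice the second formula, and $H(C)$ has no
torsion.
\end{proof}

\subsection{Regular quotients}
We now show that the quadratic form determines the product on a regular quotient.
This is the analogue for dg algebras of results in \cite{strick,jw}.

Let $F$ be a dg algebra over the polynomial algebra $R$. Assume that $R\to H(F)$
is onto, with kernel generated by a regular sequence $a_1,\ldots,a_m$. Choose
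$u_j\in F$ with $\d u_j=a_j$, and representatives $q_j,b_{ij}\in R$ of the classes
$q(a_j)$, $b(a_i,a_j)$. Let $A=\Cl_R(q)$ be the corresponding Clifford algebra,
with $\d y_j=a_j$.

\begin{proposition}\label{prop:regular}
The $R$-linear map $\psi\colon A\to F$ taking each ordered monomial $y_J$ to the
ordered monomial $u_J$ is a quasi-isomorphism. It is multiplicative up to an
$R$-linear homotopy.
\end{proposition}
\begin{proof}
The Leibniz rule shows that $\psi$ is a cochain map. It is a quasi-isomorphism
since the sequence $a_j$ is regular. We must prove that
\[ \gamma\colon A\otimes A\to F,\qquad
\alpha\otimes\beta\mapsto\psi(\alpha)\psi(\beta)-\psi(\alpha\beta) \]
is homotopic to zero. Tensor products in this proof are over $R$.

Let $F^\circ$ be the graded opposite algebra of $F$, and consider the cocycles
\[ \xi_j=1\otimes y_j-u_j\otimes1\in F^\circ\otimes A,\qquad
\eta_j=1\otimes u_j-u_j\otimes1\in F^\circ\otimes F. \]
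The square of $u_j$ in $F^\circ$ is $-u_j^2$. Hence
\[ \xi_j^2=(q_j-u_j^2)\otimes1,\qquad\eta_j^2=1\otimes u_j^2-u_j^2\otimes1, \]
and both are coboundaries. Likewise $\xi_i\xi_j+\xi_j\xi_i$ and
$\eta_i\eta_j+\eta_j\eta_i$ are coboundaries. Thus the classes $[\xi_j]$, and also
the classes $[\eta_j]$, satisfy the relations of an exterior algebra. Expanding an
ordered monomial $\xi_J$ produces only ordered monomials in the $y_j$, so that
$(1\otimes\psi)(\xi_J)=\eta_J$. It follows that
\begin{equation}\label{eq:exact}
\eta_J\eta_{J'}-(1\otimes\psi)(\xi_J\xi_{J'})
\end{equation}
is a coboundary for all $J,J'$. Indeed, both terms are cohomologous to
$\pm\eta_{J\cup J'}$, with the same sign, if $J\cap J'=\emptyset$, and to $0$
otherwise.

Let $\xi_J^{(1)},\xi_J^{(2)}\in F^\circ\otimes A\otimes A$ be the images of
$\xi_J$ under the two inclusions of $F^\circ\otimes A$. By triangularity, the
cocycles $\xi_J^{(1)}\xi_{J'}^{(2)}$ form a basis of $F^\circ\otimes A\otimes A$
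as a left $F^\circ$-module. The map $1\otimes\gamma$ takes them to the elements
\eqref{eq:exact}. Compose $1\otimes\gamma$ with the action
$F^\circ\otimes F\to F$ given by right multiplication. The result is an
$F^\circ$-linear cochain map taking a basis of cocycles to coboundaries. It is
therefore $F^\circ$-linearly homotopic to zero. Its restriction to
$1\otimes A\otimes A$ is $\gamma$.
\end{proof}

\begin{remark}
Introduce central even variables $w_j$, and choose $v_{ij}\in F$ with
$\d v_{jj}=q_j-u_j^2$ and $\d v_{ij}=b_{ij}-u_iu_j-u_ju_i$ for $i<j$. Then
$u=\sum_ju_jw_j+\sum_{i\le j}v_{ij}w_iw_j$ satisfies
\[ \d u+u^2=\sum_ja_jw_j+\sum_jq_jw_j^2+\sum_{i<j}b_{ij}w_iw_j \]
modulo cubic terms. So the quadratic form appears as a solvability condition for a
Maurer-Cartan equation with central right hand side, much as the transgression
does in \cite{am}.
\end{remark}

\section{The Clifford model}\label{sec:model}

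\subsection{The main theorem}\label{subsec:main}
Consider a homotopy pullback square of spaces
\[ \begin{CD} P @>>> Z\\ @VVV @VVV\\ B @>{\chi}>> Y\end{CD} \]
in which $B,Y,Z$ are even and $Y$ is simply connected. We make two assumptions.
\begin{enumerate}
\item[(i)] The map $H^*(Y)\to H^*(Z)$ is onto, and its kernel is generated by a
regular sequence $x_1,\ldots,x_l$.
\item[(ii)] The ring $H^*(B)$ is a complete intersection,
\[ H^*(B)=Q/(f_{l+1},\ldots,f_m),\qquad Q=k[z_1,\ldots,z_n], \]
where $f_{l+1},\ldots,f_m$ is a regular sequence.
\end{enumerate}

\begin{examples}\label{ex:squares}
Let $G$ be a compact connected Lie group such that $H^*(BG)$ is a polynomial algebra.
\begin{enumerate}
\item[(a)] Take $Y=BG$, and let $Z$ be a point. Then (i) holds, and $P\to B$ is
the principal $G$-bundle classified by $\chi$.
\item[(b)] Take for $Z\to Y$ the diagonal $BG\to BG\times BG$. Then (i) holds as
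well. If $B=BK$ for a closed subgroup $K\subset G\times G$, then $P$ is the Borel
construction for the two-sided action of $K$ on $G$.
\end{enumerate}
\end{examples}

For $j\le l$ let $f_j\in Q$ represent $\chi^*x_j$. Choose lifts
\[ \theta_\nu\in H^*(B)\ \text{ of }\Sq_2z_\nu,\qquad
\tau_j\in(x_1,\ldots,x_l)\subset H^*(Y)\ \text{ of }\Sq_2x_j. \]
The $\tau_j$ exist because $\Sq_2x_j$ restricts to zero on $Z$. Put $\tau_j=0$ for
$j>l$. Finally, choose homogeneous $q_j,b_{ij}\in Q$ such that the equations
\begin{equation}\label{eq:main}
2q_j=\sum_\nu\theta_\nu(\partial_\nu f_j)^2-\chi^*\tau_j,\qquad
b_{ij}=\sum_\nu\theta_\nu\,\partial_\nu f_i\,\partial_\nu f_j
\end{equation}
hold in $H^*(B)$. This is possible, since by \eqref{eq:sq} the right hand side of
the first equation is divisible by $2$. We call the resulting algebra
$\Cl_Q(q)$, with generators $y_1,\ldots,y_m$ and differential $\d y_j=f_j$, the
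\emph{Clifford model} of $P$.

\begin{theorem}\label{th:main}
For any such choices, and any commutative $k$-algebra $L$, there is an isomorphism
of graded algebras over $Q\otimes_kL$,
\[ H^*(P;L)\cong H\big(\Cl_Q(q)\otimes_kL,\ \d\big). \]
\end{theorem}

We first prove this with the invariants of Definition \ref{def:theta} in place of
the lifts. In Section \ref{subsec:steenrod} we show that these invariants are
lifts of Steenrod squares, and complete the proof.

\subsection{Construction of the isomorphism}
By Lemma \ref{lem:cells} there are $\EE_2$-maps
\[ \phi_\nu\colon k[z_\nu]\to C^*(B),\qquad\sigma_j\colon k[s_j]\to C^*(Y)
\quad(j\le l), \]
such that $\phi_\nu(z_\nu)$ is the class of $z_\nu$, $\sigma_j(s_j)=x_j$, and the
composite of $\sigma_j$ with $C^*(Y)\to C^*(Z)$ is homotopic to the trivial map.
The last property shows that $\theta(\sigma_j)$ restricts to zero on $Z$. That is,
\begin{equation}\label{eq:ideal}
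\theta(\sigma_j)\in(x_1,\ldots,x_l).
\end{equation}

\begin{proposition}\label{prop:model}
Put $\theta_\nu=\theta(\phi_\nu)$, and $\tau_j=-\theta(\sigma_j)$ for $j\le l$. Then
the equations \eqref{eq:main} can be solved, and the conclusion of Theorem
\ref{th:main} holds for any solution.
\end{proposition}
\begin{proof}
Let $S=k[s_1,\ldots,s_l]$ and $R=S\otimes_kQ$. Form the products
\[ \sigma=\sigma_1\cdots\sigma_l\colon S\to C^*(Y),\qquad
\Phi=(\chi^*\sigma)\cdot\phi_1\cdots\phi_n\colon R\to C^*(B), \]
and let $F=F_\Phi$. The composite of $\sigma$ with restriction to $Z$ is trivial.
This gives a map $k\otimes^{\mathbb L}_SC^*(Y)\to C^*(Z)$. It is an equivalence
by (i), as one sees from the Koszul resolution of $k$ over $S$. Together with the
Eilenberg-Moore theorem \cite{em}, we obtain
\[ k\otimes_SF\simeq C^*(Z)\otimes^{\mathbb L}_{C^*(Y)}C^*(B)\simeq C^*(P). \]
This equivalence is the map of (F4) for $\chi^*\sigma$ and
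$C^*(B)\to C^*(P)$. By (F2) and (F4) it is a map of algebras, and its
restriction to $F$ is pullback from $B$. Since $P$ has finite type over $k$, we may
extend coefficients, and find
\begin{equation}\label{eq:step}
H^*(P;L)\cong H(L\otimes_SF)
\end{equation}
as algebras over $Q\otimes_kL$.

The map $R\to H(F)=H^*(B)$ is onto. Its kernel is generated by
\[ a_j=f_j-s_j\quad(j\le l),\qquad a_j=f_j\quad(j>l), \]
and this sequence is regular by (ii). Apply Theorem \ref{th:chain} to $\Phi$. Since
$\theta(\chi^*\sigma_j)=-\chi^*\tau_j$, it says that $q_\Phi(a_j)$ and
$b_\Phi(a_i,a_j)$ solve \eqref{eq:main}. The solution in $H^*(B)$ is unique, as
this ring has no torsion. Hence any solution $q_j,b_{ij}\in Q\subset R$ may be used
in Proposition \ref{prop:regular}.

The resulting map $\psi\colon\Cl_R(q)\to F$ is a quasi-isomorphism of cofibrant dg
$R$-modules, and so is an $R$-linear homotopy equivalence. It is multiplicative up
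to $R$-linear homotopy. Both properties survive the functor $L\otimes_S-$, which
sets the $s_j$ to zero and turns $\Cl_R(q)$ into $\Cl_Q(q)\otimes_kL$. Now use
\eqref{eq:step}.
\end{proof}

\subsection{Steenrod squares}\label{subsec:steenrod}
\begin{proposition}\label{prop:steenrod}
Let $X$ be an even space, and $\phi\colon k[z]\to C^*(X)$ an $\EE_2$-map. Then
$\theta(\phi)$ is a lift of $\Sq_2\phi(z)$.
\end{proposition}
\begin{proof}
We may assume that $\frac12\notin k$. Let $\phi_0,\ldots,\phi_r$ be $\EE_2$-maps
$k[z_\nu]\to C^*(X)$, with classes $v_\nu=\phi_\nu(z_\nu)$, and suppose that
$v_0=p(v_1,\ldots,v_r)$ for a homogeneous polynomial $p$. Apply the first formula
in \eqref{eq:chain} to $a=z_0-p$, and reduce modulo $2$. This gives
\begin{equation}\label{eq:Theta}
\theta(\phi_0)\equiv\sum_{\nu\ge1}(\partial_\nu p)(v_1,\ldots,v_r)^2\,
\theta(\phi_\nu)\pmod2 .
\end{equation}
The case $p=z_1$ shows that $\theta(\phi)$ modulo $2$ depends only on
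$v=\phi(z)$. Denote it by $\Theta(v)$. By Lemma \ref{lem:cells}, $\Theta$ is defined
on all homogeneous classes of positive degree, and it is natural for maps of even
spaces. We show in three steps that $\Theta=\Sq_2$.

First let $t\in H^2(\CP^\infty)$ be the generator, so that $\Theta(t)$ is either $0$ or
$t$. Apply Proposition \ref{prop:model} to the circle bundle over $B=\CP^\infty$ with
Euler class $2t$, whose total space is homotopy equivalent to $\RP^\infty$. Here
$Y=\CP^\infty$ also, and we may write $\theta(\phi_1)=ct$ and
$\theta(\sigma_1)=c't$ with $c,c'\in k$. Then \eqref{eq:main} gives
$y^2=(2c+c')t$. Over $\F_2$ the differential of the model is zero, and $y$ is the
generator of $H^1(\RP^\infty;\F_2)$. Its square is nonzero, so $c'$ is odd. Thus
$\Theta(t)=t=\Sq_2t$.

Next, comparing \eqref{eq:Theta} with \eqref{eq:sq}, we see that $\Theta=\Sq_2$ on
every product $(\CP^\infty)^r$.

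Finally, let $v\in H^{2n}(X)$ be arbitrary, with $n\ge1$. Let $W$ be the space
$\Omega^\infty\Sigma^{2n}MU$, localized so that its homotopy groups are
$k$-modules, and let $\kappa\in H^{2n}(W)$ be its fundamental class. We use two known
facts. The space $W$ is even \cite{wilson,rw}. The mod $2$ homology of the even
spaces of the spectrum $MU$ is generated, as a Hopf ring, by classes in degree
zero and classes coming from $\CP^\infty$ \cite{rw}. The second fact implies that
$H_*(W;\F_2)$ is spanned by the images of maps $(\CP^\infty)^r\to W$. Hence
$\Theta(\kappa)=\Sq_2\kappa$, by the previous step. The homotopy groups of $W$ are
finitely generated free $k$-modules in even degrees, and $X$ has no odd cohomology.
So there is no obstruction to lifting $v\colon X\to K(k,2n)$ to $W$. By naturality,
$\Theta(v)=\Sq_2v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{prop:steenrod} and \eqref{eq:ideal}, the classes in Proposition
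\ref{prop:model} are among the choices allowed in Section \ref{subsec:main}. It
remains to see that all choices of $\theta_\nu,\tau_j,q_j,b_{ij}$ give the same
cohomology ring. We apply Lemma \ref{lem:twist} over $Q\otimes_kL$, and recall that
$q$ matters only modulo $(f_1,\ldots,f_m)$.

Changing $\theta_\nu$ by $2c$ adds $c\lambda_\nu^2$ to $q$, where
$\lambda_\nu(y_j)=\partial_\nu f_j$. This is covered by part (b) of the lemma. If
$\tau_j$ is changed by $2c$, then $c\in(x_1,\ldots,x_l)$, because $H^*(Z)$ has no
torsion. So $q_j$ changes by an element of $(f_1,\ldots,f_m)$.
\end{proof}

\subsection{The Chevalley-Koszul complex}
In the situation of Theorem \ref{th:main}, consider the commutative differential
algebra
\begin{equation}\label{eq:ck}
H^*(B;L)\otimes\wedge(y_1,\ldots,y_l),\qquad\d y_j=\chi^*x_j .
\end{equation}

\begin{corollary}\label{cor:ck}
The cohomology of \eqref{eq:ck} is isomorphic to $H^*(P;L)$ as a graded
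$H^*(B;L)$-module. If $2$ is invertible in $L$, the two are isomorphic as graded
$H^*(B;L)$-algebras.
\end{corollary}
\begin{proof}
Sending $y_j$ to zero for $j>l$ defines a map of differential algebras from
$\Cl_Q(0)\otimes_kL$ to \eqref{eq:ck}. For $L=k$ it is a quasi-isomorphism by (ii).
Both complexes are then free over $k$, so the same holds for all $L$. The first claim
follows, since $\Cl_Q(q)$ and $\Cl_Q(0)$ agree as complexes of $Q$-modules.

If $2$ is invertible in $L$, then $q$ is congruent to
$\sum_\nu\frac12\theta_\nu\lambda_\nu^2$ modulo $(f_1,\ldots,f_m)$. By Lemma
\ref{lem:twist} it may be replaced by $0$.
\end{proof}

\section{Homogeneous spaces}\label{sec:homog}
In this section $G$ and $K$ are compact connected Lie groups. We say that $K$ has
\emph{no torsion over $k$} if $H^*(K;k)$ is torsion free. In this case $H^*(BK)$ is a
polynomial algebra \cite{borel}. Products of tori, unitary, special unitary and
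symplectic groups have no torsion over $\Z$.

\subsection{Groups without torsion}
\begin{theorem}\label{th:free}
Suppose that $G$ and $K$ have no torsion over $k$.
\begin{enumerate}
\item[(a)] If $K\subset G$, then the ring $H^*(G/K;L)$ is the cohomology of Cartan's
complex \eqref{eq:cartan} with coefficients in $L$, equipped with the product
\eqref{eq:intro}.
\item[(b)] If $K\subset G\times G$ acts freely on $G$ by left and right
multiplication, the same description holds for the biquotient. Here $x_j$ and
$\tau_j$ are replaced by $x_j\otimes1-1\otimes x_j$ and
$\tau_j\otimes1-1\otimes\tau_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem \ref{th:main} to Examples \ref{ex:squares}, with $B=BK$ and $m=l$.
\end{proof}
When $2$ is invertible, Corollary \ref{cor:ck} recovers the description of these rings
in \cite{franz,carlson}.

\begin{example}
Let $G=U(n)$, and let $K$ be its center, with $H^*(BK;\Z)=\Z[z]$. The Chern class
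$c_j$ restricts to $\binom njz^j$. We take $\theta=z$ and, by Wu's formula,
$\tau_j=\sum_{i<j}c_ic_{2j-1-i}$. The latter restricts to
$\frac12\binom{2n}{2j-1}z^{2j-1}$. Hence, for every commutative ring $L$, the ring
$H^*(PU(n);L)$ is the cohomology of the $L[z]$-algebra with generators
$y_1,\ldots,y_n$, differential $\d y_j=\binom njz^j$, and relations
\[ \begin{split}
y_iy_j+y_jy_i&=ij\binom ni\binom nj\,z^{i+j-1}\qquad(i\ne j),\\
y_j^2&=\Big(\frac{j^2}2\binom nj^2-\frac14\binom{2n}{2j-1}\Big)z^{2j-1}.
\end{split} \]
For $j=1$ this is $y_1^2=\binom n2z$.
\end{example}

\subsection{Groups with torsion}
Now let $G$ be arbitrary, with maximal torus $T$. To verify assumption (ii) we work one
prime at a time. By a \emph{residue field} of $k$ we mean $\Q$, or $\F_p$ for a prime
$p$ that is not invertible in $k$.

\begin{lemma}\label{lem:local}
Let $H$ be a finitely generated commutative $k$-algebra, graded in even degrees
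$\ge0$, free over $k$, and with $H^0=k$. If $H\otimes_k\F$ is a complete intersection
over $\F$ for every residue field $\F$, then $H$ is a complete intersection over $k$.
\end{lemma}
\begin{proof}
Choose a surjection from a polynomial algebra $Q$ onto $H$, with kernel $J$, and let
$N=J/Q^+J$. Since $H$ is free, $J\otimes\F$ is the kernel of
$Q\otimes\F\to H\otimes\F$. By assumption its minimal generators form a regular
sequence. Their number $\dim_\F(N\otimes\F)$ is therefore the codimension of
$H\otimes\F$. This does not depend on $\F$, since the Hilbert series does not. Hence
the finitely generated $k$-module $N$ is free.

Lift a homogeneous basis of $N$ to $J$. The lifts generate $J$, and form a regular
sequence in every $Q\otimes\F$. In each degree their Koszul complex is finitely
generated and free over $k$. By the universal coefficient theorem it has no higher
homology.
\end{proof}

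\begin{proposition}\label{prop:ci}
If $K\subset G$ has no torsion over $k$, then $B=EK\times_K(G/T)$ is even, and
$H^*(B)=H^*_K(G/T)$ is a complete intersection.
\end{proposition}
\begin{proof}
The space $B$ is a bundle over $BK$ with fiber $G/T$, and both of these are even.
Thus $B$ is even, and $H^*(B)$ is a free $H^*(BK)$-module of finite rank, with
quotient ring $H^*(G/T)$.

Over a field, a flat extension of a complete intersection whose fiber is a complete
intersection is again a complete intersection \cite{avramov}. By Lemma
\ref{lem:local}, it is therefore enough to show that $H^*(G/T;\F)$ is a complete
intersection for every residue field. For $\F=\Q$ this is Borel's presentation
\cite{borel}. For $\F=\F_p$ we use the results of Kac \cite{kac} on the
characteristic map
\[ c\colon H^*(BT;\F_p)\to H^*(G/T;\F_p). \]
The kernel of $c$ is generated by a regular sequence; $H^*(G/T;\F_p)$ is a free module
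over the image of $c$; and its quotient by the ideal generated by
$c(H^2(BT;\F_p))$ is a tensor product of truncated polynomial algebras. The claim
follows by a second application of \cite{avramov}.
\end{proof}

\begin{theorem}\label{th:general}
Let $G$ be any compact connected Lie group, and $K$ a closed connected subgroup without
torsion over $k$. Then the ring $H^*(G/K;L)$ is the cohomology of the Clifford model of
the principal $T$-bundle
\[ EK\times_KG\longrightarrow EK\times_K(G/T), \]
with coefficients in $L$. In particular there is an isomorphism of graded modules
\[ H^*(G/K;L)\cong\Tor_{H^*(BT)}\big(H^*_K(G/T),L\big), \]
which can be chosen multiplicative if $2$ is invertible in $L$.
\end{theorem}
\begin{proof}
Since $K$ acts freely on $G$, the total space is homotopy equivalent to $G/K$. By
Proposition \ref{prop:ci}, Theorem \ref{th:main} and Corollary \ref{cor:ck} apply, with
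$Y=BT$ and $Z$ a point. The complex \eqref{eq:ck} computes the $\Tor$ group.
\end{proof}

\begin{corollary}\label{cor:serre}
For every compact connected Lie group $G$, the integral Leray-Serre spectral sequence
of $G\to G/T$ degenerates at $E_3$, and $H^*(G;\Z)\cong E_3$ as graded groups.
\end{corollary}
\begin{proof}
The term $E_3$ is the cohomology of \eqref{eq:ck} for $B=G/T$. So the isomorphism is the
case $K=\{1\}$ of Theorem \ref{th:general}. Comparing ranks, we see that all later
differentials have finite image. A nonzero differential with finite image strictly
lowers the order of the torsion subgroup. But the torsion of $H^*(G;\Z)$ has order at
most that of the torsion of $E_\infty$. Hence these differentials vanish.
\end{proof}

The last example shows that the quadratic form is needed even for a simply connected
group and integer coefficients.

\begin{example}
Let $G=G_2$ and $K=\{1\}$. The space $G_2/T$ is the flag bundle of the complex tangent
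bundle of $S^6=G_2/SU(3)$. Hence $H^*(G_2/T;\Z)$ is the quotient of
$Q=\Z[t_1,t_2,v]$, with $|t_i|=2$ and $|v|=6$, by
\[ f_3=t_1^2+t_1t_2+t_2^2,\qquad f_4=2v-t_1t_2(t_1+t_2),\qquad f_5=v^2 . \]
The Chern classes of the torus bundle are $f_1=t_1$ and $f_2=t_2$. Since $v$ comes from
$S^6$, we may take $(\theta_1,\theta_2,\theta_3)=(t_1,t_2,0)$. In $H^*(G_2/T;\Z)$ we find
\[ 2q_3=t_1(2t_1+t_2)^2+t_2(t_1+2t_2)^2=4t_1^3+4t_2^3+10v . \]
The cocycle $\alpha=y_3-(t_1+t_2)y_1-t_2y_2$ generates $H^3(G_2;\Z)$. Its square is
congruent to $q_3$, and hence to $v$, modulo $(f_1,\ldots,f_5)$. This recovers the
known fact that $[\alpha]^2$ is the nonzero element of $H^6(G_2;\Z)=\Z/2$. In the
cohomology of \eqref{eq:ck}, by contrast, all classes of odd degree have square zero.
\end{example}

\begin{thebibliography}{99}

\bibitem{am} A. Alekseev and E. Meinrenken, \emph{Equivariant cohomology and the
Maurer-Cartan equation}, Duke Math. J. \textbf{130} (2005); arXiv:math/0406350.

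\bibitem{avramov} L. Avramov, \emph{Flat morphisms of complete intersections}, Dokl.
Akad. Nauk SSSR \textbf{225} (1975).

\bibitem{bm} M. Basterra and M. Mandell, \emph{Homology of $E_n$ ring spectra and
iterated THH}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{baum} P. Baum, \emph{On the cohomology of homogeneous spaces}, Topology
\textbf{7} (1968).

\bibitem{bg} D. Benson and J. Greenlees, \emph{Formality of cochains on $BG$}, Bull.
London Math. Soc. \textbf{55} (2023).

\bibitem{borel} A. Borel, \emph{Sur la cohomologie des espaces fibr\'es principaux et
des espaces homog\`enes de groupes de Lie compacts}, Ann. of Math. \textbf{57} (1953).

\bibitem{carlson} J. D. Carlson, \emph{The cohomology of biquotients via a product on
the two-sided bar construction}, with an appendix by J. D. Carlson and M. Franz,
arXiv preprint (2021).

\bibitem{cartan} H. Cartan, \emph{La transgression dans un groupe de Lie et dans un
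espace fibr\'e principal}, Colloque de topologie (espaces fibr\'es), Bruxelles, 1950,
57--71.

\bibitem{dz} H. Duan and X. Zhao, \emph{Schubert calculus and cohomology of Lie
groups. Part I}, arXiv preprint.

\bibitem{em} S. Eilenberg and J. C. Moore, \emph{Homology and fibrations I}, Comment.
Math. Helv. \textbf{40} (1966).

\bibitem{franz} M. Franz, \emph{The cohomology rings of homogeneous spaces}, J. Topol.
\textbf{14} (2021); arXiv:1907.04777.

\bibitem{franztoric} M. Franz, \emph{The cohomology rings of smooth toric varieties and
quotients of moment-angle complexes}, Geom. Topol. \textbf{25} (2021).

\bibitem{gkrw} S. Galatius, A. Kupers, and O. Randal-Williams, \emph{Cellular
$E_k$-algebras}, arXiv:1805.07184.

\bibitem{gm} V. K. A. M. Gugenheim and J. P. May, \emph{On the theory and applications
of differential torsion products}, Mem. Amer. Math. Soc. \textbf{142} (1974).

\bibitem{hw} J. Hahn and D. Wilson, \emph{Redshift and multiplication for truncated
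Brown-Peterson spectra}, Ann. of Math. \textbf{196} (2022).

\bibitem{horel} G. Horel, \emph{$E_2$-formality via obstruction theory}, arXiv preprint.

\bibitem{hms} D. Husemoller, J. C. Moore, and J. Stasheff, \emph{Differential
homological algebra and homogeneous spaces}, J. Pure Appl. Algebra \textbf{5} (1974).

\bibitem{jw} A. Jeanneret and S. W\"uthrich, \emph{Quadratic forms classify products on
quotient ring spectra}, Algebr. Geom. Topol. \textbf{12} (2012).

\bibitem{kac} V. G. Kac, \emph{Torsion in cohomology of compact Lie groups and Chow
rings of reductive algebraic groups}, Invent. Math. \textbf{80} (1985), 69--79.

\bibitem{ha} J. Lurie, \emph{Higher Algebra}, version of September 2017.

\bibitem{rot} J. Lurie, \emph{Rotation invariance in algebraic $K$-theory}, preprint
(2015).

\bibitem{munk} H. J. Munkholm, \emph{The Eilenberg-Moore spectral sequence and strongly
homotopy multiplicative maps}, J. Pure Appl. Algebra \textbf{5} (1974).

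\bibitem{rw} D. C. Ravenel and W. S. Wilson, \emph{The Hopf ring for complex
cobordism}, J. Pure Appl. Algebra \textbf{9} (1977), 241--280.

\bibitem{strick} N. P. Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math.
Soc. \textbf{351} (1999).

\bibitem{wilson} W. S. Wilson, \emph{The $\Omega$-spectrum for Brown-Peterson
cohomology. Part I}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem{wolf} J. Wolf, \emph{The cohomology of homogeneous spaces}, Amer. J. Math.
\textbf{99} (1977).

\end{thebibliography}

\end{document}
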